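\documentclass[12pt]{amsart}
\usepackage{enumerate}
\usepackage{amsfonts,amssymb,a4wide}

\title[Model transition and central values]{Model transition and non-vanishing of central $L$-values}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\A}{\mathbb{A}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\bs}{\backslash}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\PGL}{\operatorname{PGL}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\SO}{\operatorname{SO}}
\newcommand{\Un}{\operatorname{U}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\As}{\operatorname{As}}
\newcommand{\AI}{\operatorname{AI}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\mf}{\mathfrak}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\sprod}[2]{\left\langle#1,#2\right\rangle}
\newcommand{\abs}[1]{\left|{#1}\right|}
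\newcommand{\sm}[4]{\left(\begin{smallmatrix}{#1}&{#2}\\{#3}&{#4}\end{smallmatrix}\right)}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\begin{document}

\begin{abstract}
We show that a conjugate symplectic automorphic $L$-function of degree at most six has infinitely many
anticyclotomic twists which do not vanish at the center, and prove an analogue for symplectic $L$-functions
of degree at most eight. The proof is a global transition from the Whittaker model to a Bessel model.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $G$ be a reductive group over a number field $F$ and let $\pi$ be a cuspidal representation of $G(\A)$.
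Integrating the forms in $\pi$ against an automorphic character of a subgroup realizes $\pi$ in an induced space,
unless the integral vanishes identically. It is usually hard to decide whether it does.
For the Whittaker coefficients of quasi-split classical groups the situation is well understood, since the descent method of
Ginzburg--Rallis--Soudry \cite{GRS} produces generic cusp forms with a prescribed lift to the general linear group.
For Bessel periods the obstruction is the central value of an $L$-function, and much less is known.

Over a $p$-adic field, Lapid and Mao \cite{LM} constructed explicit transitions between several models of one representation.
We consider a global counterpart of their problem.
Can the non-vanishing of the Whittaker coefficient be transported to a period which detects a central value?
We will see that it can for the quasi-split groups $\Un_6$ and $\SO_9$, the second period being a Bessel period
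over an anisotropic torus (Theorem \ref{thm: periods}). This has the following consequences.

Let $E/F$ be a quadratic extension.
A unitary cuspidal representation $\Pi$ of $\GL_l(\A_E)$ is \emph{conjugate symplectic} if the Asai $L$-function $L(s,\Pi,\As^-)$
has a pole at $s=1$. A character of $E^*\bs\A_E^*$ is \emph{anticyclotomic} if it is trivial on $\A^*$.
Our first result (Theorem \ref{thm: unitary}) is that
\begin{quote}
\emph{if $\Pi_1,\dots,\Pi_r$ are conjugate symplectic and their degrees add up to at most $6$, then
\[
L(\tfrac12,\Pi_1\otimes\chi)\cdots L(\tfrac12,\Pi_r\otimes\chi)\ne0
\]
for infinitely many anticyclotomic characters $\chi$.}
\end{quote}
The existence of one such $\chi$, in any degree, is a conjecture of Jiang and Zhang \cite[Conjecture 1.1 and Corollary 1.2]{JZ2}.
They proved it in degree at most four, and reduced the general case to a conjecture on subregular Fourier coefficients.
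Thus we settle their non-vanishing conjecture in degrees five and six.
(The conjugate orthogonal case, with $\chi$ of the opposite parity, follows by twisting.)

A unitary cuspidal representation $\Pi$ of $\GL_{2l}(\A)$ is \emph{symplectic} if $L(s,\Pi,\wedge^2)$ has a pole at $s=1$.
Write $\AI(\chi)$ for the automorphic induction of $\chi$ to $\GL_2(\A)$.
Our second result (Theorem \ref{thm: orthogonal}) is that
\begin{quote}
\emph{if $\Pi_1,\dots,\Pi_r$ are symplectic and their degrees add up to at most $8$, then infinitely many quadratic extensions $E/F$
admit an anticyclotomic character $\chi$, with $\chi^2\ne1$, such that
\[
L(\tfrac12,\Pi_1\times\AI(\chi))\cdots L(\tfrac12,\Pi_r\times\AI(\chi))\ne0.
\]}
\end{quote}
For instance, any four cuspidal representations of $\PGL_2$ have a common dihedral twist with non-zero central values.
For three representations the quadratic extension can be prescribed (Corollary \ref{cor: GL2}).
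In all of these statements the number field and the local components are arbitrary. In particular, Maass forms are allowed.

Let us compare this with other non-vanishing results.
The case of degree two has a long history; see \cite{CV} and the references therein.
For two holomorphic modular forms, simultaneous non-vanishing of dihedral twists was obtained by Saha--Schmidt \cite{SS}.
For twists by Dirichlet characters, analytic methods reach degree three by Luo \cite{Luo} and degree four by Radziwi\l\l--Yang \cite{RY}.
In higher degree there are $p$-adic methods, which require the representation to be cohomological (e.g., \cite{DJR}).
There is also the theorem of W.~Zhang \cite[Theorem 1.2]{Zh}, in which a representation of degree $l+1$ is twisted by one of degree $l$
rather than by a character.

The proof goes as follows. The nilpotent orbit of type $(3,3)$ in $\Un_6$, and that of type $(4,4,1)$ in $\SO_9$,
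has a copy $H$ of $\SL_2$ in its centralizer.
The associated Fourier (or Fourier--Jacobi) coefficient of a cusp form is a rapidly decreasing function on $H$ (or on its double cover).
Its constant term is an integral over a unipotent subgroup $Q$ of $G$, and unfolds to a mixture of Whittaker and Bessel coefficients.
By the functional equation of the Eisenstein series on $H$, this constant term has a symmetry under the Weyl element $w$ of $H$.
The key point is that \emph{the symmetry does not preserve the Whittaker part}.

To exhibit this we use cusp forms which transform, under a small compact open subgroup at one place,
by the character attached to an element $\Xi$ of the Lie algebra.
For a suitable regular nilpotent $\Xi$ these forms have non-zero Whittaker coefficients,
whereas only Bessel coefficients contribute to the constant term of their translates by $w$.
In the terminology of \S\ref{sec: localized}, we prove a chain of implications
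\[
(N,\Xi)\ \Longrightarrow\ (Q,\Xi)\ \Longrightarrow\ (Q,\Ad(w)\Xi)\ \Longrightarrow\ (N',\Xi')
\]
in which the first pair is a Whittaker coefficient and the last is a Bessel coefficient.

Several ingredients are borrowed.
The outer implications are root exchanges in the sense of \cite[\S7.1]{GRS}.
They are modeled on the transition in \cite[\S9]{LM}, which concerns the orbit of type $(2n,2n)$ of the symplectic group,
and we organize them by deforming a grading, following Gomez--Gourevitch--Sahi \cite{GGS}.
The coefficient of type $(3,3)$ appears in the work of Bump--Ginzburg \cite{BG}, who paired it with an Eisenstein series
to represent the spin $L$-function of $\operatorname{GSp}_6$, and in that of Ginzburg--Rallis \cite{GR}.
The test vectors go back to Rodier \cite{Ro} and M\oe glin--Waldspurger \cite{MW87}; see also Nelson--Venkatesh \cite{NV}.
To pass from periods to $L$-values we use the descent, together with the direction of the Gan--Gross--Prasad conjecture proved in \cite{JZ1, BC}.

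The method has limits. It does not reach the conjecture of Jiang--Zhang in degree greater than six (Remark \ref{rem: limit}).
It controls $\chi$ at one finite place only, so we do not claim that $\chi$ has finite order, and we give no count by conductor.

In \S\ref{sec: groups} we introduce the relevant unipotent subgroups.
Root exchange for localized cusp forms is carried out in \S\ref{sec: localized}, and the symmetry under $w$ is proved in \S\ref{sec: fe}.
These are combined in \S\ref{sec: transition}, and the $L$-values are treated in \S\ref{sec: values}.
The elements $\Xi$ are written down in an appendix.

\subsection{Notations}
Throughout, $F$ is a number field with ring of adeles $\A$.
For a finite place $v$ we denote by $\OO$ the ring of integers of $F_v$, by $\p$ its maximal ideal,
and by $\A^v$ the adeles away from $v$.
Lie algebras are denoted by Gothic letters. We write $[R]=R(F)\bs R(\A)$, and give $[R]$ volume one when it is compact.

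By a cuspidal representation we mean the space of smooth vectors in an irreducible subrepresentation of the cuspidal spectrum.
Its elements are rapidly decreasing. It is \emph{generic} if its Whittaker coefficient with respect to some non-degenerate
character is not identically zero. All $L$-functions include the archimedean factors.

\section{Some unipotent subgroups} \label{sec: groups}

\subsection{Notations}
We treat the unitary and the orthogonal case together.
\begin{itemize}
\item $W=F\epsilon_1\oplus F\epsilon_2$ carries the alternating form $J$ with $J(\epsilon_1,\epsilon_2)=1$.

\item In the \emph{unitary case} $n=3$, $E=F(\delta)$ is a quadratic extension with $\Delta=\delta^2\in F$, and $V=E^3\otimes_FW$.
The form on $V$ is the tensor product of $J$ and the antidiagonal hermitian form with $(e_i,e_{4-i})=1$. It is skew-hermitian, and $G=\Un(V)$.

\item In the \emph{orthogonal case} $n=4$, $\delta=1$, and $V$ is the orthogonal sum $(F^4\otimes W)\oplus Fe_0$, where $(e_0,e_0)=1$.
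The form on the first summand is the tensor product of $J$ and the antidiagonal alternating form with $(e_i,e_{5-i})=(-1)^i$.
It is symmetric, and $G=\SO(V)$.

\item $\sprod XY=\tr_V(XY)$. This is an $F$-valued non-degenerate invariant form on $\g$.

\item $B=TN$ is the Borel subgroup of upper triangular matrices in the basis
\[
e_1\otimes\epsilon_1,\dots,e_n\otimes\epsilon_1,\ e_0,\ e_1\otimes\epsilon_2,\dots,e_n\otimes\epsilon_2.
\]
(Omit $e_0$ in the unitary case.) The opposite Borel subgroup is $\bar B$.

\item $V_i$ is the span of the first $i$ basis vectors, and $V'$ is the span of $e_n\otimes\epsilon_1$, $e_0$ and $e_1\otimes\epsilon_2$.
The unipotent radical of the stabilizer of $V_1\subset\dots\subset V_{n-1}$ is $N'$.

\item $H=1\otimes\SL(W)\subset G$, with upper triangular subgroup $B_H=T_HN_H$ and Weyl element $w=1\otimes\sm01{-1}0$.

\item $S$ is the $n\times n$ shift matrix, $Se_i=e_{i-1}$, $Se_1=0$. We define elements of $\g$ by
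\[
f=\delta S^t\otimes1,\qquad h=\diag(n-1,n-3,\dots,1-n)\otimes1,\qquad z=1\otimes\diag(1,-1).
\]
Then $f$ and $h$ are part of an $\mf{sl}_2$-triple which is centralized by $H$, and $[h,f]=-2f$.

\item $\g_{i,j}$ is the subspace on which $\ad h=i$ and $\ad z=j$. We call $(i,j)$ its weight.
We write $\g_i$ and $\g_{\ge i}$ for the corresponding sums over all $j$.
\end{itemize}

The weights with $j>0$ are $(i,2)$, $i=0,\pm2,\pm4$, and in the orthogonal case also $(i,1)$, $i=\pm1,\pm3$.
Those with $j<0$ are their negatives. If $j=0$ then $i$ is even.

\subsection{A slice}
Let $\Sigma\subset\g(F)$ be the affine space of the elements
\begin{equation} \label{eq: slice}
\Xi=f+\delta\sum_{l=1}^nS^{l-1}\otimes A_l+\Xi_\eta,
\end{equation}
where the $A_l$ are $2\times2$ matrices of the following shape.
In the unitary case $A_l=\sm pu{u'}{\bar p}$ with $p\in E$ and $u,u'\in F\delta$, and $\Xi_\eta=0$.
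In the orthogonal case $A_1$ and $A_3$ have trace zero, $A_2$ and $A_4$ are scalar, $\eta=\eta_1\epsilon_1+\eta_2\epsilon_2\in W$, and
\[
\Xi_\eta(x)=(x,e_0)\,e_1\otimes\eta-(x,e_1\otimes\eta)\,e_0.
\]
The space $\Sigma$ is stable under $H(F)$, and $\Sigma-f\subset\g_{\ge0}$.

The part of $\Sigma-f$ with $j<0$ is the sum of three lines. We denote the coordinates on them by $b$, $a$, $d$.
If such a line has weight $(i,j)$, we attach to it the number $\lambda$ such that $i+\lambda j=-1$:
\[
\renewcommand{\arraystretch}{1.25}
\begin{array}{l|ccc|c|ccc}
&b(\Xi)&a(\Xi)&d(\Xi)&\text{weights}&\lambda_b&\lambda_a&\lambda_d\\ \hline
\text{unitary}&(A_1)_{21}&(A_2)_{21}&(A_3)_{21}&(0,-2),\ (2,-2),\ (4,-2)&\frac12&\frac32&\frac52\\
\text{orthogonal}&(A_1)_{21}&(A_3)_{21}&\eta_2&(0,-2),\ (4,-2),\ (3,-1)&\frac12&\frac52&4
\end{array}
\]

\subsection{}
Let $\Lambda=\{\frac12,\frac32,\frac52\}$ in the unitary case and $\Lambda=\{\frac12,\frac32,2,\frac52,4\}$ in the orthogonal case.
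These are the positive values of $\lambda$ for which $i+\lambda j=1$ for some weight. For $\lambda\in\Lambda$ set
\[
\mf c_\lambda=\bigoplus_{i+\lambda j>1}\g_{i,j},\qquad
\mf x_\lambda=\bigoplus_{\substack{i+\lambda j=1\\j>0}}\g_{i,j},\qquad
\mf y_\lambda=\bigoplus_{\substack{i+\lambda j=1\\j<0}}\g_{i,j},
\]
and let $\mf k_\lambda$ be the centralizer of $f$ in $\mf x_\lambda$.
Then $\mf u_\lambda=\mf c_\lambda+\mf x_\lambda+\mf y_\lambda$ is a nilpotent Lie algebra and $[\mf u_\lambda,\mf u_\lambda]\subset\mf c_\lambda$.
Let $R_\lambda^+$, $R_\lambda^-$ and $Q_\lambda$ be the unipotent groups with Lie algebras
\[
\mf r_\lambda^+=\mf c_\lambda+\mf x_\lambda,\qquad\mf r_\lambda^-=\mf c_\lambda+\mf y_\lambda,\qquad\mf q_\lambda=\mf r_\lambda^-+\mf k_\lambda.
\]
We abbreviate $Q=Q_{1/2}$.

\begin{lemma} \label{lem: groups}
\begin{enumerate}
\item \label{part: chain} If $\lambda<\lambda'$ are consecutive elements of $\Lambda$ then $R^+_\lambda=R^-_{\lambda'}$.
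Moreover, $R^+_{\lambda_d}=N$, $R^+_{\lambda_a}=N'$ and $\mf r^-_{1/2}=\g_{\ge2}+\g_{1,1}$.
\item \label{part: kernel} $\mf k_\lambda=0$ unless $\lambda\in\{\lambda_b,\lambda_a,\lambda_d\}$. In that case $\mf k_\lambda$ is a line,
which pairs non-trivially with the line of the corresponding coordinate. We have $\mf k_{1/2}=\mf n_H$.
\item \label{part: pairing} $(X,Y)\mapsto\sprod f{[X,Y]}$ is a perfect pairing between $\mf x_\lambda/\mf k_\lambda$ and $\mf y_\lambda$.
\end{enumerate}
\end{lemma}

\begin{proof}
The first part is read off from the list of weights.
(The weight dual to that of $d$ belongs to the simple root group of $N$ which is not contained in $N'$.)

The centralizer of $f$ in $\g$ is obtained from the description of $\Sigma-f$ by replacing $S$ by $S^t$ and $e_1$ by $e_n$.
Since $\tr(S^l(S^t)^l)\ne0$ for $l<n$ and $(e_1,e_n)\ne0$, the second part follows.

If $\g_{i,j}\subset\mf x_\lambda$ then $i<1$, so that $\ad f:\g_{i,j}\rightarrow\g_{i-2,j}$ is onto by the representation theory of $\mf{sl}_2$.
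The target is dual to $\g_{2-i,-j}$, and these spaces exhaust $\mf y_\lambda$. This gives the last part.
\end{proof}

We say that $\Xi\in\Sigma$ is \emph{$\lambda$-admissible} if those among its coordinates $b$, $a$, $d$ whose attached number is
strictly less than $\lambda$ vanish.

\begin{lemma} \label{lem: admissible}
Let $\Xi$ be $\lambda$-admissible. Then $\Xi-f$ is orthogonal to $\mf r_\lambda^-$, and $\Xi$ is orthogonal to
$[\mf r^+_\lambda,\mf r^+_\lambda]$ and to $[\mf q_\lambda,\mf q_\lambda]$. For $X,Y\in\mf u_\lambda$ we have
\begin{equation} \label{eq: translate}
\sprod{\Ad(\exp Y)\Xi}X=\sprod\Xi X-\sprod f{[Y,X]}.
\end{equation}
The last term vanishes if $X$ or $Y$ lies in $\mf c_\lambda+\mf k_\lambda$.
\end{lemma}

\begin{proof}
A component of $\Xi-f$ of weight $(i,j)$ has $i\ge0$. It is therefore orthogonal to $\mf y_\lambda$,
and it can pair non-trivially with $\mf c_\lambda$ only if $i+\lambda j<-1$. This forces $j<0$, and is then excluded by admissibility.
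Thus $\Xi$ may be replaced by $f$ on commutators of $\mf u_\lambda$.
The remaining claims follow since $f$ is orthogonal to every $\g_{i,j}$ except $\g_{2,0}$, and commutes with $\mf k_\lambda$.
\end{proof}

\subsection{Bessel periods} \label{sec: bessel}
Let $\psi$ be a non-trivial character of $F\bs\A$. For $X\in\g(F)$ we write $\psi_X(\exp Y)=\psi(\sprod XY)$.
If $R$ is a unipotent subgroup and $X$ is orthogonal to $[\mf r,\mf r]$, then $\psi_X$ is a character of $[R]$, and we set
\[
\varphi^{R,X}(g)=\int_{[R]}\varphi(rg)\psi_X(r)^{-1}\,dr.
\]

Suppose that $XV_i\subset V_{i+1}$ and $XV_i\not\subset V_i$ for $1\le i\le n-2$, and that
$X(e_{n-1}\otimes\epsilon_1)\in y+V_{n-1}$ for some $y\in V'$ with $(y,y)\ne0$.
Then $\varphi^{N',X}$ is a Fourier coefficient attached to the subregular orbit.
The character $\psi_X$ of $N'$ is fixed by the torus $T_y\subset G$, which is the unitary (resp., special orthogonal) group
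of the orthogonal complement of $y$ in $V'$.
This is the norm one torus $E^1$ of a quadratic algebra $E$, which in the orthogonal case depends on $y$.
If $E$ is a field and $\chi$ is a character of the compact group $[T_y]$, the \emph{Bessel period} with respect to $\chi$ is
\[
\int_{[T_y]}\varphi^{N',X}(t)\chi(t)\,dt.
\]

The map $x\mapsto x/\bar x$ identifies the characters of $[E^1]$ with the anticyclotomic characters of $E$.
Let $v$ be an odd place unramified in $E$ and let $l\ge2$. We say that $\chi$ has \emph{conductor $l$ at $v$} if it is trivial on
the elements of $E^1(F_v)$ which are congruent to $1$ modulo $\p^l$, but not on those congruent to $1$ modulo $\p^{l-1}$.

\begin{lemma} \label{lem: torus}
Let $\Xi\in\Sigma$ with $A_1=\diag(\alpha,-\alpha)$ and $a=a(\Xi)\ne0$, and put $d=d(\Xi)$.
Then $X=\Xi$ satisfies the conditions above, with $y$ a multiple of $y_+$, where
$y_\pm=e_n\otimes\epsilon_1\pm a\,e_1\otimes\epsilon_2$.
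\begin{enumerate}
\item In the unitary case $\mf t_y$ is spanned by $Z=\delta\cdot\operatorname{pr}$, where $\operatorname{pr}$ is the orthogonal projection to $Ey_-$,
and $\sprod\Xi Z=-\Delta d/2a$.
\item In the orthogonal case $E=F(\sqrt{2a})$, $\mf t_y$ is spanned by $Z:x\mapsto(x,y_-)e_0-(x,e_0)y_-$, and $\sprod\Xi Z=2d$.
\end{enumerate}
\end{lemma}

\begin{proof}
The first claim is immediate from \eqref{eq: slice}. The vectors $y_+$ and $y_-$ are orthogonal, and they are anisotropic since $a\ne0$.

In the unitary case $\bar a=-a$. In the given basis of $V'$ we have
\[
\operatorname{pr}=\frac12\begin{pmatrix}1&-a^{-1}\\-a&1\end{pmatrix},
\]
and the diagonal block of $\Xi$ on $V'$ is $\delta\sm\alpha0d{-\alpha}$. The trace of the product gives the formula.

In the orthogonal case the complement of $y_+$ has the orthogonal basis $e_0,y_-$ with $(e_0,e_0)=1$ and $(y_-,y_-)=-2a$.
Also, $\sprod\Xi Z=2(\Xi e_0,y_-)=2(e_1\otimes\eta,e_4\otimes\epsilon_1)=2\eta_2$.
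\end{proof}

\section{Localized Fourier coefficients} \label{sec: localized}

\subsection{}
Our basis of $V$ defines integral structures on $G$ and $\g$.
Fix a finite place $v$. By discarding finitely many places, depending only on $G$, we assume that the following hold.
\begin{itemize}
\item The residual characteristic is larger than $10$, $F_v$ is absolutely unramified, and $\delta$ is a unit at $v$.
\item The form $\sprod\cdot\cdot$ and the pairings in Lemma \ref{lem: groups} are perfect over $\OO$.
\end{itemize}
Let $K=G(\OO)$, and let $K_m=\exp(\p^m\g(\OO))$ be its principal congruence subgroup of level $m\ge1$.

In this section and the next we fix $m$, a cuspidal representation $\pi$ of $G(\A)$, and a character $\psi$ such that
\begin{equation} \label{eq: conductor}
\psi_v\text{ is trivial on }\p^{2m}\text{ but not on }\p^{2m-1}.
\end{equation}
All the elements $\Xi$ below are assumed to be integral at $v$.
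The formula $\psi_\Xi(\exp Y)=\psi_v(\sprod\Xi Y)$ then defines a character of $K_m/K_{2m}$.
It determines $\Xi$ modulo $\p^m$, and depends only on this class. Let
\[
\pi(\Xi)=\{\varphi\in\pi:\varphi(gk)=\psi_\Xi(k)\varphi(g)\text{ for all }k\in K_m\}.
\]
This space is stable under right translation by $K_m\times G(\A^v)$.

\begin{definition}
Let $R$ be a unipotent subgroup of $G$ and let $\Xi\in\g(F)$ be orthogonal to $[\mf r,\mf r]$.
We say that $(R,\Xi)$ \emph{occurs} in $\pi$ if $\varphi^{R,\Xi}(e)\ne0$ for some $\varphi\in\pi(\Xi)$.
\end{definition}

This property depends only on the linear form defined by $\Xi$ on $\mf r$ and on the class of $\Xi$ modulo $\p^m$.

\begin{lemma} \label{lem: moves}
Let $R$ and $\Xi$ be as in the definition, and let $R'\subset R$ be a subgroup with $[\mf r,\mf r]\subset\mf r'$.
\begin{enumerate}
\item \label{part: conj} If $(R,\Xi)$ occurs and $\gamma\in G(F)\cap K$, then $(\gamma R\gamma^{-1},\Ad(\gamma)\Xi)$ occurs.
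\item \label{part: shrink} If $(R,\Xi)$ occurs then $(R',\Xi)$ occurs.
\item \label{part: expand} If $(R',\Xi)$ occurs then $(R,\Xi')$ occurs for some $\Xi'\in\g(F)$ such that $\Xi'\equiv\Xi\pmod{\p^m}$
and $\Xi'-\Xi$ is orthogonal to $\mf r'$.
\end{enumerate}
\end{lemma}

\begin{proof}
For the first part, replace $\varphi$ by $\varphi(\cdot\,\gamma)$ and use left invariance under $\gamma$.

For $\varphi\in\pi(\Xi)$ consider the function $r\mapsto\varphi^{R',\Xi}(r)\psi_\Xi(r)^{-1}$.
It descends to the compact abelian group $R(F)R'(\A)\bs R(\A)=[\mf r/\mf r']$, it is invariant under $R(F_v)\cap K_m$,
and its integral is $\varphi^{R,\Xi}(e)$.

If the integral is non-zero then $\varphi^{R',\Xi}(r)\ne0$ for some $r$.
Since $R(F)$ is dense in $R(F_v)$, we may take $r\in K_m\times G(\A^v)$. Then $\varphi(\cdot\,r)\in\pi(\Xi)$, which proves the second part.

Conversely, if $\varphi^{R',\Xi}(e)\ne0$ then the function has a non-zero Fourier coefficient.
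The corresponding character is $\psi\circ\ell$ for an $F$-linear form $\ell$ on $\mf r/\mf r'$.
By invariance and \eqref{eq: conductor} we have $\ell(\mf r(\OO))\subset\p^m$.
Hence $\ell$ is given by the pairing with an element of $\g(F)\cap\p^m\g(\OO)$, and we take this element for $\Xi'-\Xi$.
\end{proof}

\subsection{Root exchange}

\begin{proposition} \label{prop: exchange}
Let $\lambda\in\Lambda$ and let $\Xi\in\Sigma$ be $\lambda$-admissible.
Then $(R^+_\lambda,\Xi)$ occurs in $\pi$ if and only if $(Q_\lambda,\Xi)$ does.
\end{proposition}

\begin{proof}
Let $C$ be the group with Lie algebra $\mf c=\mf c_\lambda+\mf k_\lambda$.
Let $L$ be one of the groups $R^+_\lambda$ and $Q_\lambda$, and let $L^*$ be the other.
It is enough to show that $(L,\Xi)$ occurs if and only if $(C,\Xi)$ does.
One direction is Lemma \ref{lem: moves}(\ref{part: shrink}).

Suppose that $(C,\Xi)$ occurs. By Lemma \ref{lem: moves}(\ref{part: expand}), $(L,\Xi')$ occurs for some $\Xi'\equiv\Xi\pmod{\p^m}$
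which agrees with $\Xi$ on $\mf c$.
By Lemma \ref{lem: groups}(\ref{part: pairing}), the spaces $\mf l/\mf c$ and $\mf l^*/\mf c$ are in perfect duality, over $F$ as well as over $\OO$.
Thus, by \eqref{eq: translate}, there is $Y\in\mf l^*(F)\cap\p^m\g(\OO)$ such that $\Ad(\gamma)\Xi$ and $\Xi'$ agree on $\mf l$, where $\gamma=\exp Y$.
As $\gamma\in K_m$, these two elements are also congruent modulo $\p^m$. Therefore $(L,\Ad(\gamma)\Xi)$ occurs.
Since $\gamma$ normalizes $L$, we conclude by Lemma \ref{lem: moves}(\ref{part: conj}).
\end{proof}

\begin{corollary} \label{cor: down and up}
Let $\Xi\in\Sigma$ with $b(\Xi)=0$.
\begin{enumerate}
\item \label{part: down} If $a(\Xi)=0$ and $(N,\Xi)$ occurs, then $(Q,\Xi)$ occurs.
\item \label{part: up} If $(Q,\Xi)$ occurs, then $(N',\Xi')$ occurs for some $\Xi'\in\Sigma$ which differs from $\Xi$ only in the coordinate $a$,
and such that $a(\Xi')\equiv a(\Xi)\pmod{\p^m}$.
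\end{enumerate}
\end{corollary}

\begin{proof}
In the first part $\Xi$ is $\lambda$-admissible for all $\lambda\in\Lambda$.
If $(R^+_\lambda,\Xi)$ occurs then so does $(Q_\lambda,\Xi)$ by the proposition, and hence $(R^-_\lambda,\Xi)$ by Lemma \ref{lem: moves}(\ref{part: shrink}).
By Lemma \ref{lem: groups}(\ref{part: chain}) we may descend through $\Lambda$, from $R^+_{\lambda_d}=N$ to $Q_{1/2}=Q$.

In the second part $\Xi$ is $\lambda$-admissible for $\lambda\le\lambda_a$.
We have $Q_\lambda=R^-_\lambda$ for $\frac12<\lambda<\lambda_a$ by Lemma \ref{lem: groups}(\ref{part: kernel}).
Applying the proposition in increasing order of $\lambda$, we find that $(R^-_{\lambda_a},\Xi)$ occurs.
By Lemma \ref{lem: moves}(\ref{part: expand}), $(Q_{\lambda_a},\Xi')$ occurs for some $\Xi'\equiv\Xi\pmod{\p^m}$ which agrees with $\Xi$ on $\mf r^-_{\lambda_a}$.
The line of the coordinate $a$ is orthogonal to $\mf r^-_{\lambda_a}$ and dual to $\mf k_{\lambda_a}$, so we may take $\Xi'-\Xi$ on this line.
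Then $\Xi'$ is $\lambda_a$-admissible. One more application of the proposition shows that $(R^+_{\lambda_a},\Xi')=(N',\Xi')$ occurs.
\end{proof}

\section{A functional equation} \label{sec: fe}

\subsection{Constant terms on $\SL_2$}
Let $\widetilde H(\A)$ be $H(\A)$ in the unitary case and its metaplectic double cover in the orthogonal case.
In the latter case all functions and characters on $\widetilde H(\A)$ and its subgroups are genuine,
and we view $H(F)$, $N_H(\A)$ and $H(\OO)$ as subgroups through their canonical splittings.
A tilde denotes the inverse image in $\widetilde H(\A)$. The group $\widetilde T_H(\A)$ is abelian.
We put $\abs t=\abs x$ if $t$ lies over $\diag(x,x^{-1})$.

Let $\mathbf K$ be the standard maximal compact subgroup of $\widetilde H(\A)$, and $\mathbf K^v$ its part away from $v$.
Let $K^H_m=K_m\cap H(F_v)$, and denote by $w_v$ the image of $w$ in $H(\OO)$.
The constant term of a function $\phi$ along $N_H$ is denoted by $\phi_0$.

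\begin{lemma} \label{lem: SL2}
Let $\sigma\in\OO^*$ and let $\vartheta$ be the restriction of $\psi_{\sigma z}$ to $K^H_m$.
Let $\phi$ be a smooth rapidly decreasing function on $H(F)\bs\widetilde H(\A)$ such that $\phi(gk)=\vartheta(k)\phi(g)$ for all $k\in K^H_m$.
If $\phi_0(e)\ne0$, then $\phi_0(gw_v)\ne0$ for some $g\in\widetilde H(\A^v)$.
\end{lemma}

\begin{proof}
Suppose on the contrary that $\phi_0(gw_v)=0$ for all $g\in\widetilde H(\A^v)$. Since $F^*$ is dense in $F_v^*$, it follows that
\begin{equation} \label{eq: vanishing}
\phi_0(tk)=0\quad\text{for all }t\in\widetilde T_H(\A),\ k\in\mathbf K^v\cdot B_H(\OO)w_vK^H_m.
\end{equation}

The function $\phi_0(t)$ is bounded, and decreases rapidly as $\abs t\rightarrow\infty$.
By Fourier analysis on $T_H(F)\bs\widetilde T_H(\A)$, there is a unitary character $\mu$ of this group such that the continuous function
\[
I(k)=\int_{[T_H]}\phi_0(tk)\mu(t)\abs t\,dt
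\]
on $\mathbf K$ is non-zero at $k=e$. Necessarily $\mu=\vartheta^{-1}$ on $T_H\cap K^H_m$.

Consider the sections $\xi_s(utk)=\mu(t)\abs t^{s+1}\xi(k)$ of the principal series $I(\mu,s)$, with $\xi=\xi_v\otimes\xi^v$.
We take $\xi_v$ to be supported in $\widetilde B_H(\OO)K^H_m$ and equal to $\vartheta^{-1}$ on $K^H_m$.
This is possible because $\vartheta$ is trivial on $N_H\cap K^H_m$.
Let $\mathcal E(\xi_s)$ be the Eisenstein series and set
\[
Z(s)=\int_{[H]}\phi(g)\mathcal E(g,\xi_s)\,dg.
\]
This is a meromorphic function of $s$, since $\phi$ is rapidly decreasing.
Unfolding shows that $Z(2)$ is a non-zero multiple of $\int_{\mathbf K^v}I(k)\xi^v(k)\,dk$.
We may therefore choose a $\mathbf K^v$-finite $\xi^v$ for which $Z\not\equiv0$.

On the other hand, $\mathcal E(\xi_s)=\mathcal E(M(s)\xi_s)$, where $M(s):I(\mu,s)\rightarrow I(\mu^w,-s)$ is the intertwining operator
\cite[IV.1]{MW}. (That reference includes covering groups.)
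Put $\xi'_s=M(s)\xi_s$. For $\operatorname{Re}s<-1$, away from the poles, unfolding gives
\begin{equation} \label{eq: dual}
Z(s)=\int_{\mathbf K}\int_{[T_H]}\phi_0(tk)\xi'_s(tk)\abs t^{-2}\,dt\,dk.
\end{equation}
The section $\xi'_s$ transforms by $\vartheta^{-1}$ under $K^H_m$ on the right.
It transforms by $\vartheta$ under $B_H\cap K^H_m$ on the left, since $\mu^w=\mu^{-1}$ on $T_H\cap K^H_m$.

Let $k=k^vk_v$ with $k^v\in\mathbf K^v$ and $k_v\in H(\OO)$, and suppose that $\xi'_s(k)\ne0$. Comparing the two transformation rules we get
\[
\vartheta(x)=\vartheta(k_v^{-1}xk_v)^{-1}\quad\text{for all }x\in B_H\cap K^H_m.
\]
As $\sigma$ is a unit, this means that $\Ad(k_v)z\equiv-z$ modulo $\mf n_H(\OO)+\p^m\mf h(\OO)$.
Every element of $-z+\mf n_H(\OO)$ is conjugate under $N_H(\OO)$ to $-z=\Ad(w)z$,
and the centralizer of $z$ in $H(\OO/\p^m)$ is $T_H(\OO/\p^m)$. Hence $k_v\in B_H(\OO)w_vK^H_m$.
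By \eqref{eq: vanishing} the integrand in \eqref{eq: dual} is zero. Thus $Z\equiv0$, a contradiction.
\end{proof}

\subsection{}
We apply this to a Fourier--Jacobi coefficient of a cusp form on $G$.

\begin{proposition} \label{prop: reflection}
Let $\Xi\in\Sigma$ with $A_1=\diag(\alpha,-\alpha)$, where $\alpha$ is a unit at $v$.
If $(Q,\Xi)$ occurs in $\pi$ then so does $(Q,\Ad(w)\Xi)$.
\end{proposition}

\begin{proof}
Let $U=\exp\g_{\ge1}$ and $R=R^-_{1/2}$, so that $Q=RN_H$ and $\mf u=\mf r\oplus\g_{1,-1}$.
Both $\Xi$ and $\Ad(w)\Xi$ agree with $f$ on $\mf q$.

Let $\omega$ be the representation of $U(\A)$ induced from the character $\psi_f$ of $R(\A)$, realized on the Schwartz space of $\g_{1,-1}(\A)$.
In the unitary case $\g_1=0$, so $\omega=\psi_f$, and we extend it trivially to $H(\A)$.
In the orthogonal case $\omega$ is the Schr\"odinger representation of the Heisenberg group of the symplectic plane $\g_1$,
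and we extend it to $U(\A)\rtimes\widetilde H(\A)$ by the Weil representation.
In both cases $(\omega(r)\Phi)(0)=\psi_f(r)\Phi(0)$ for $r\in Q(\A)$, and $(\omega(\exp Y)\Phi)(0)=\Phi(Y)$ for $Y\in\g_{1,-1}(\A)$.

We take $\Phi=\Phi_v\otimes\Phi^v$, where $\Phi_v$ is the characteristic function of $\p^m\g_{1,-1}(\OO)$.
By \eqref{eq: conductor} the lattice $\p^m\g_1(\OO)$ is self-dual. Therefore $\Phi_v$ spans the $\psi_f$-eigenspace of $U\cap K_m$.
This line is stable under the perfect group $H(\OO)$, so $\Phi_v$ is fixed by $H(\OO)$.

For $\varphi\in\pi(\Xi)$ define
\[
\phi(g)=\int_{[U]}\varphi(ug)\overline{\theta_\Phi(ug)}\,du,\qquad
\theta_\Phi(x)=\sum_{\gamma\in R(F)\bs U(F)}(\omega(\gamma x)\Phi)(0).
\]
This is a smooth function on $H(F)\bs\widetilde H(\A)$. It transforms under $K^H_m$ by $\psi_\Xi$, which equals $\psi_{\sigma z}$ there for $\sigma=\delta\alpha$.

It is also rapidly decreasing. Indeed, the vector $x=e_1\otimes\epsilon_1$ is fixed by $UN_H$.
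Hence, if $g=u'tk$ lies in a Siegel set of $\widetilde H(\A)$ and $u\in U(\A)$, then the height of $(ug)^{-1}x$ is at most a constant times
a fixed negative power of $\abs t$.
Since $\varphi$ is rapidly decreasing, $\varphi(ug)=O(\abs t^{-A})$ for every $A$, while $\theta_\Phi$ has moderate growth.

Unfolding the theta series we get
\begin{equation} \label{eq: constant}
\phi_0(g)=\int_{\g_{1,-1}(\A)}\varphi^{Q,f}(\exp(Y)g)\overline{(\omega(g)\Phi)(Y)}\,dY.
\end{equation}
Choose $\varphi\in\pi(\Xi)$ with $\varphi^{Q,f}(e)\ne0$.
Since $\Xi$ is orthogonal to $\g_1$, the form $\varphi$ is invariant under $\exp(\p^m\g_{1,-1}(\OO))$.
Taking $\Phi^v\ge0$ with sufficiently small support around $0$, we obtain $\phi_0(e)\ne0$.

By Lemma \ref{lem: SL2} we have $\phi_0(gw_v)\ne0$ for some $g\in\widetilde H(\A^v)$.
As $w_v$ fixes $\Phi_v$, formula \eqref{eq: constant} provides $Y$ with $Y_v\in\p^m\g_{1,-1}(\OO)$ and $\varphi^{Q,f}(\exp(Y)gw_v)\ne0$.
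The right translate of $\varphi$ by $\exp(Y)gw_v$ lies in $\pi(\Ad(w)\Xi)$. The proposition follows.
\end{proof}

\section{Model transition for generic cusp forms} \label{sec: transition}

For $\Xi\in\Sigma$ we write $a^*(\Xi)=a(\Ad(w)\Xi)$ and $d^*(\Xi)=d(\Ad(w)\Xi)$.
The following lemma, which is proved in Appendix \ref{sec: elements}, is the reason why $w$ does not preserve the Whittaker part.

\begin{lemma} \label{lem: elements}
There exists a nilpotent element $\Xi\in\Sigma$ such that $A_1=\diag(\alpha,-\alpha)$ and
\begin{equation} \label{eq: conditions}
a(\Xi)=0,\qquad\alpha\cdot d(\Xi)\cdot a^*(\Xi)\cdot d^*(\Xi)\ne0.
\end{equation}
In the orthogonal case we can take $2a^*(\Xi)=4(c^3-2c+1)$ for any $c\in F$ such that $(c^3-2c+1)(c^2-4c+2)\ne0$.
\end{lemma}

\begin{theorem} \label{thm: periods}
Let $\pi$ be a generic cuspidal representation of $G(\A)$.
\begin{enumerate}
\item In the unitary case, let $v$ be a finite place outside a finite set depending only on $E/F$.
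Then for every sufficiently large $m$, $\pi$ has a non-zero Bessel period with respect to a character of conductor $2m$ at $v$.
\item In the orthogonal case, there are infinitely many quadratic extensions $E/F$ such that $\pi$ has a non-zero Bessel period
with respect to a character $\chi$ of $[E^1]$ with $\chi^2\ne1$.
\end{enumerate}
\end{theorem}

\begin{proof}
Fix $\Xi$ as in Lemma \ref{lem: elements}. Let $f_0$ be the sum of $f$ and the component of $\Xi$ on the line of the coordinate $d$.
Then $f_0$ is a sum of non-zero elements of all the negative simple root spaces.
Since $b(\Xi)=a(\Xi)=0$ we have $\Xi\in f_0+\mf b$.
By Kostant's theorem \cite[Theorem 1.2]{Ko}, $N$ acts simply transitively on the nilpotent elements of $f_0+\mf b$.
Thus $\Xi=\Ad(u_0)f_0$ for a unique $u_0\in N$, and $u_0\in N(F)$ by uniqueness.

Let $v$ be a place as in \S\ref{sec: localized} at which $\Xi$ and $u_0$ are integral and the four factors in \eqref{eq: conditions} are units.
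This excludes finitely many places. In the orthogonal case assume in addition that $2a^*(\Xi)$ is not a square in $F_v$.

Conjugation by an element $t$ of the adjoint torus $T_{\ad}(F)$ takes the data of \S\ref{sec: bessel} to data of the same kind, with the same $E$ and $\chi$.
We are therefore free to replace $\pi$ by the space of the forms $g\mapsto\varphi(tgt^{-1})$, $\varphi\in\pi$.
The group $T_{\ad}(F)$ acts transitively on the non-degenerate characters of $[N]$.
So, fixing a non-trivial character $\psi^0$ of $F\bs\A$, we may assume that some $\varphi_0\in\pi$ has a non-zero Whittaker coefficient
at $e$ with respect to $\psi^0_{f_0}$.

Let $m$ be so large that $\varphi_0$ is fixed by $K_m$ and $\psi^0_v$ is trivial on $\p^{2m}$.
Choose $\kappa\in F^*$ such that $\psi=\psi^0(\kappa\,\cdot)$ satisfies \eqref{eq: conductor}. Then $\abs\kappa_v\ge1$.
Let $t\in T_{\ad}(F)$ act by $\kappa$ on each simple root space, and replace $\pi$ by its conjugate under $t$.
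The form $\varphi_1(g)=\varphi_0(tgt^{-1})$ satisfies $\varphi_1^{N,f_0}(e)\ne0$. It is fixed by $\bar B\cap K_m$, because $\abs\kappa_v\ge1$.
We have $K_m=(N\cap K_m)(\bar B\cap K_m)$, and $\psi_{f_0}$ is trivial on the second factor.
Hence, with normalized measures, the projection of $\varphi_1$ to $\pi(f_0)$ is
\[
\int_{N\cap K_m}\varphi_1(\cdot\,u)\psi_{f_0}(u)^{-1}\,du,
\]
and it has the same Whittaker coefficient at $e$ as $\varphi_1$. Thus $(N,f_0)$ occurs in $\pi$.

We now obtain in turn that
\begin{enumerate}[(i)]
\item $(N,\Xi)$ occurs, by Lemma \ref{lem: moves}(\ref{part: conj}) with $\gamma=u_0$;
\item $(Q,\Xi)$ occurs, by Corollary \ref{cor: down and up}(\ref{part: down});
\item $(Q,\Ad(w)\Xi)$ occurs, by Proposition \ref{prop: reflection};
\item $(N',\Xi')$ occurs, by Corollary \ref{cor: down and up}(\ref{part: up}).
\end{enumerate}
Here $\Xi'\in\Sigma$ has $A_1=\diag(-\alpha,\alpha)$, $a(\Xi')\equiv a^*(\Xi)\pmod{\p^m}$ and $d(\Xi')=d^*(\Xi)$.
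In particular, $a(\Xi')$ and $d(\Xi')$ are units at $v$, and Lemma \ref{lem: torus} applies to $\Xi'$.
In the orthogonal case $2a(\Xi')$ is a non-square unit at $v$, so $E$ is a field in which $v$ is inert.

Take $\varphi\in\pi(\Xi')$ with $\varphi^{N',\Xi'}(e)\ne0$. The restriction of $\varphi^{N',\Xi'}$ to the compact group $[T_y]$ is non-zero,
so the Bessel period of $\varphi$ is non-zero for some $\chi$.
This restriction transforms by $\psi_{\Xi'}$ under $T_y\cap K_m$, and hence $\chi=\psi_{\Xi'}^{-1}$ on this group.
The element $Z$ of Lemma \ref{lem: torus} generates $\mf t_y(\OO)$, and $\sprod{\Xi'}Z$ is a unit.
By \eqref{eq: conductor}, $\chi$ has conductor $2m$ at $v$. This proves the first part.
Note that $\chi$ is non-trivial on a pro-$p$ group with $p$ odd, so that $\chi^2\ne1$.

For the second part, let $E_1,\dots,E_s$ be any quadratic extensions of $F$.
Choose a finite place $v_1$ which is unramified in all of them, and $c\in F$ of valuation $-1$ at $v_1$.
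Then $c^2-4c+2\ne0$, and $c^3-2c+1$ has valuation $-3$.
The field $E_0=F(\sqrt{c^3-2c+1})$ is ramified at $v_1$, so it is not contained in $E_1\cdots E_s$.
By Chebotarev's theorem, infinitely many places are inert in $E_0$ and split in $E_1,\dots,E_s$.
We run the argument above with the element $\Xi$ attached to $c$ and with one of these places as $v$.
The resulting field $E$ is inert at $v$, and hence differs from $E_1,\dots,E_s$.
\end{proof}

\begin{remark} \label{rem: limit}
The subgroups of \S\ref{sec: groups} make sense for $\Un_{2n}$ with any $n$.
However, the off-diagonal entries of the matrix $\mathsf P(x)$ of Appendix \ref{sec: elements} then have degree $n-2$,
and the reflection leads to the orbit of type $(n+2,n-2)$. This orbit is subregular only for $n=3$.
\end{remark}

\section{Non-vanishing of central values} \label{sec: values}

We use two known results. Let $\Pi_1,\dots,\Pi_r$ be pairwise inequivalent cuspidal representations of general linear groups.
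In the unitary case assume that they are conjugate symplectic (over $E$), of total degree $6$.
In the orthogonal case assume that they are symplectic (over $F$), of total degree $8$.
\begin{enumerate}[(A)]
\item There is a generic cuspidal representation $\pi$ of $G(\A)$ whose functorial lift agrees with $\Pi_1\boxplus\dots\boxplus\Pi_r$
at almost all places. This is the descent \cite[Theorem 3.1]{GRS}.
\item Suppose that such a $\pi$ has a non-zero Bessel period with respect to a character $\chi$ with $\chi^2\ne1$. Then
$\prod_iL(\frac12,\Pi_i\otimes\chi)\ne0$ in the unitary case, and $\prod_iL(\frac12,\Pi_i\times\AI(\chi))\ne0$ in the orthogonal case.
This is \cite[Theorem 5.7]{JZ1}. The unitary case is also proved in \cite[\S1.3]{BC}.
\end{enumerate}
The paper \cite{JZ1} is written in the framework of the endoscopic classification. Theorem \ref{thm: periods} does not depend on it.
Each factor in (B) is holomorphic at $\frac12$, so the product is non-zero only if every factor is.

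\begin{theorem} \label{thm: unitary}
Let $E/F$ be a quadratic extension of number fields, and let $\Pi_i$, $i=1,\dots,r$, be conjugate symplectic cuspidal
representations of $\GL_{n_i}(\A_E)$ with $n_1+\dots+n_r\le6$.
Then there are infinitely many anticyclotomic characters $\chi$ of $E$ such that
\[
L(\tfrac12,\Pi_i\otimes\chi)\ne0,\qquad i=1,\dots,r.
\]
More precisely, for every finite place $v$ of $F$ outside a finite set depending only on $E/F$, and every sufficiently large $m$,
there is such a $\chi$ of conductor $2m$ at $v$.
\end{theorem}

\begin{proof}
We may discard repetitions among the $\Pi_i$.
There are infinitely many Hecke characters of $E$ whose restriction to $\A^*$ is the quadratic character of $E/F$, and these are conjugate symplectic.
Adjoining some of them, we may assume that the $\Pi_i$ are pairwise inequivalent and of total degree $6$.
Now apply (A), the first part of Theorem \ref{thm: periods}, and (B).
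\end{proof}

\begin{theorem} \label{thm: orthogonal}
Let $F$ be a number field, and let $\Pi_i$, $i=1,\dots,r$, be symplectic cuspidal representations of $\GL_{2n_i}(\A)$ with $n_1+\dots+n_r\le4$.
Then there are infinitely many quadratic extensions $E/F$ which admit an anticyclotomic character $\chi$ such that $\chi^2\ne1$ and
\[
L(\tfrac12,\Pi_i\times\AI(\chi))\ne0,\qquad i=1,\dots,r.
\]
\end{theorem}

\begin{proof}
Discarding repetitions and adjoining cuspidal representations of $\PGL_2(\A)$, we may assume that the $\Pi_i$ are pairwise inequivalent
and of total degree $8$. Now apply (A), the second part of Theorem \ref{thm: periods}, and (B).
\end{proof}

\begin{corollary} \label{cor: GL2}
Let $\sigma_1,\dots,\sigma_4$ be cuspidal representations of $\PGL_2(\A)$.
\begin{enumerate}
\item Every quadratic extension $E/F$ has infinitely many anticyclotomic characters $\chi$ such that $L(\frac12,\sigma_i\times\AI(\chi))\ne0$ for $i=1,2,3$.
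\item Infinitely many quadratic extensions $E/F$ have an anticyclotomic character $\chi$ such that $L(\frac12,\sigma_i\times\AI(\chi))\ne0$ for $i=1,2,3,4$.
\end{enumerate}
\end{corollary}

\begin{proof}
The base change of $\sigma_i$ to $E$ is either a conjugate symplectic cuspidal representation or the sum of two conjugate symplectic characters.
So the first part follows from Theorem \ref{thm: unitary}. The second is a special case of Theorem \ref{thm: orthogonal}.
\end{proof}

\appendix
\section{Two nilpotent elements} \label{sec: elements}

We prove Lemma \ref{lem: elements} by computing characteristic polynomials.
Let $\Xi\in\Sigma$ with $A_1=\diag(\alpha,-\alpha)$ and $a(\Xi)=0$, and write $d$, $a^*$, $d^*$ for its coordinates. Since
\[
\Ad(w)\begin{pmatrix}x_{11}&x_{12}\\x_{21}&x_{22}\end{pmatrix}=\begin{pmatrix}x_{22}&-x_{21}\\-x_{12}&x_{11}\end{pmatrix},
\]
we have $(A_2)_{12}=-a^*$ and $(A_3)_{12}=-d^*$ in the unitary case, and $(A_3)_{12}=-a^*$ and $\eta=-d^*\epsilon_1+d\epsilon_2$ in the orthogonal case.

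Put $\mathsf M=S^t\otimes1+\sum_lS^{l-1}\otimes A_l$ and $\tau=x-A_1$, and consider the equation
\[
(x-\mathsf M)\sum_ie_i\otimes y_i=e_1\otimes\eta.
\]
Its components along $e_n,\dots,e_2$ read $y_{i-1}=\tau y_i-\sum_{l\ge2}A_ly_{i+l-1}$. They express all the $y_i$ in terms of $y_n$.
The component along $e_1$ then becomes $\mathsf P(x)y_n=\eta$ for a $2\times2$ matrix $\mathsf P(x)$, and $\det(x-\mathsf M)=\det\mathsf P(x)$.

\subsection{The unitary case}
Here $\Xi=\delta\mathsf M$ and
\[
\mathsf P(x)=\tau^3-\tau A_2-A_2\tau-A_3=\begin{pmatrix}p(x)&2a^*x+d^*\\-d&\bar p(x)\end{pmatrix},
\]
where $p(x)=(x-\alpha)^3-2(A_2)_{11}(x-\alpha)-(A_3)_{11}$.
Any monic cubic over $E$ whose coefficient of $x^2$ lies in $F\delta$ arises in this way, and this coefficient is $-3\alpha$.
The element $\Xi$ is nilpotent if and only if
\begin{equation} \label{eq: nilU}
p(x)\bar p(x)+d(2a^*x+d^*)=x^6.
\end{equation}
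Choose $c\in F^*$ with $c^2\ne-3\Delta$ and let
\[
p(x)=x^3+2\Delta x+4c\Delta+\delta\,(2x^2+2cx+\Delta-c^2).
\]
Then $\alpha\ne0$ and $p(0)\ne0$. Multiplying out gives
\[
p(x)\bar p(x)=x^6+4c\Delta(3\Delta+c^2)x+p(0)\bar p(0).
\]
Taking $d=\delta$, equation \eqref{eq: nilU} determines $a^*,d^*\in F\delta$, and both are non-zero.

\subsection{The orthogonal case}
Here $A_2$ and $A_4$ are scalars, and
\[
\mathsf P(x)=\tau^4-3A_2\tau^2+A_2^2-\tau A_3-A_3\tau-A_4=\begin{pmatrix}p(x)&2a^*x\\0&p(-x)\end{pmatrix},
\]
where $p(x)=(x-\alpha)^4-3A_2(x-\alpha)^2-2(A_3)_{11}(x-\alpha)+A_2^2-A_4$.
Any monic quartic over $F$ arises in this way, and its coefficient of $x^3$ is $-4\alpha$.
Taking the Schur complement with respect to $e_0$, and using $(e_4,e_1)=1$, we get
\begin{align*}
\det(x-\Xi)&=\det\mathsf P(x)\,\big(x+J(\mathsf P(x)^{-1}\eta,\eta)\big)\\
&=xp(x)p(-x)+dd^*\big(p(x)-p(-x)\big)-2a^*d^2x.
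\end{align*}
Let $d=1$ and $p(x)=x^4+2x^3+2x^2+2cx+4c-2$. Then $\alpha\ne0$, and
\[
p(x)p(-x)=x^8-4(c^2-4c+2)x^2+(4c-2)^2,\qquad p(x)-p(-x)=4x^3+4cx.
\]
Therefore $\det(x-\Xi)=x^9$ precisely when
\[
d^*=c^2-4c+2,\qquad 2a^*=(4c-2)^2+4cd^*=4(c^3-2c+1).
\]
This completes the proof of Lemma \ref{lem: elements}. \qed

\end{document}
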